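\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Examples}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathfrak H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spf}{\mathrm{Sp}_4}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\underline{\mathrm{Hom}}}
\newcommand{\Res}{\mathrm{Res}}
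\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\Be}{\mathrm B}
\newcommand{\sa}{\mathsf a}
\newcommand{\sm}{\mathsf m}
\newcommand{\To}{\longrightarrow}

\begin{document}
\title[Regulators of triple products and symmetric squares]{Regulators of triple products and symmetric squares of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We are concerned with the values of triple product and symmetric square $L$-functions at integers which are \emph{not} critical. Beilinson conjectured \cite{Be1} that such a value is a regulator. In the formulation by mixed motives \cite{Sc2}, this says that it is the period of an extension. We construct the required extension in two situations:
\begin{enumerate}
\item For $L(f\otimes g\otimes h,n)$, where $f,g,h$ are newforms of arbitrary levels, characters and weights $\geq 2$, at every integer $n$ in the region of absolute convergence for which the conjecture predicts a single class.
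\item For the symmetric square of any such newform, twisted by any Dirichlet character, at all large integers of one parity. This includes $L(\Sym^2C,n)$ for every elliptic curve $C$ over $\Q$ and every even $n\geq4$.
\end{enumerate}
It follows that all these numbers are periods, as predicted in \cite[Ch.~3]{KZ}.

The extensions lie in the cohomology of a Siegel threefold relative to a product of two modular curves. A holomorphic Eisenstein class $\Omega$ on the threefold has a second representative $\Omega'$, adapted to the conjugate Hodge filtration. We write down a real analytic modular solution of
$$d\Theta=\Omega-\Omega'\ ,$$
and the regulator is the Petersson product of $\Theta$ with two cusp forms.

We work with Nori motives. We do not prove that our classes come from algebraic $K$-theory, as the original form of the conjecture requires. Nor do we address their integrality, or show that they span the group of all extensions.

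\section{Beilinson's conjecture in rank one}

\subsection{Periods of extensions}
Let $E$ be a number field containing the Fourier coefficients and character values under discussion. A \emph{motive} is a Nori motive over $\Q$ with coefficients in $E$. We use the following facts \cite[Ch.~9--10]{HM}. Motives form a rigid abelian tensor category with exact faithful Betti and de Rham realisations, and pure motives are semisimple. Voevodsky's geometric motives map to its derived category, so that correspondences, residues and the maps in relative cohomology sequences are morphisms of motives.

Fix $E\subset\C$ and write $M_\C=M_B\otimes_E\C=M_{dR}\otimes_E\C$. The real Frobenius $F_\infty$, extended $\C$-linearly, exchanges the Hodge filtration $F$ with its conjugate $\overline F$. We write $x\sim y$ if $x/y\in E^\times$. All our constructions are made over $E$, and each such ratio will be the same element of $E$ for every embedding of $E$ in $\C$.

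Let $M$ be pure of weight $\leq-3$. The map $M_B^+\otimes\C\to M_\C/F^0$ is injective. The dimension $\varrho(M)$ of its cokernel is the number of classes predicted by Beilinson. Suppose that $\varrho(M)=1$, and consider an extension
\begin{equation}\label{ext}
0\To M\To\cE\To E(0)\To0\ .
\end{equation}
Then $\cE_B^+$ and $\cE_{dR}/F^0=M_{dR}/F^0$ have the same dimension. Let $c^+(\cE)$ be the determinant of the period map between them, in $E$-rational bases.

\begin{defn}
We say that $M$ satisfies the \emph{weak Beilinson conjecture for mixed motives} if there is an extension \eqref{ext} with $c^+(\cE)\sim L(M,0)$.
\end{defn}

To compute $c^+(\cE)$, choose a lift $\xi\in F^0\cE_\C$ of $1$ and put
\begin{equation}\label{xdef}
x=F_\infty\xi-\xi\ \in\ M_\C\ .
\end{equation}
Then $F_\infty x=-x$. The element $\xi+F_\infty\xi\in\cE_B^+\otimes\C$ lifts $2$ and is congruent to $x$ modulo $F^0$. Hence, if $b_1,\ldots,b_d$ is a basis of $M_B^+$,
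\begin{equation}\label{cplus}
c^+(\cE)\ \sim\ \det(x,b_1,\ldots,b_d)\ ,
\end{equation}
the determinant being taken in a basis of $M_{dR}/F^0$.

\subsection{Statements}
For a cuspidal newform $f$ of weight $k_f\geq2$ and character $\chi_f$, let $M(f)$ be the motive with $L(M(f),s)=L(f,s)$ \cite{Sc1}. Let $\Ad M(f)$ be the trace zero part of its endomorphisms. For a Dirichlet character $\psi$, let $[\psi]$ be the Artin motive whose $L$-function is $L(\psi,s)$.

\begin{thm}\label{thmtriple}
Let $f,g,h$ be newforms with $k_f\geq k_g\geq k_h\geq2$. Let $n$ be an integer such that $2n\geq k_f+k_g+k_h$ and
\begin{equation}\label{range}
\max(k_f,\,k_g+k_h-1)\ \leq\ n\ \leq\ k_f+k_h-2\ .
\end{equation}
Then $M(f)\otimes M(g)\otimes M(h)(n)$ satisfies the weak Beilinson conjecture for mixed motives.
\end{thm}

The first hypothesis says that the weight is $\leq-3$. The second says that $\varrho=1$. Indeed, the Hodge types of the triple product fall into four conjugate pairs, whose larger indices are
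$$\max(k_f-1,k_g+k_h-2)\ \leq\ k_f+k_h-2\ \leq\ k_f+k_g-2\ \leq\ k_f+k_g+k_h-3\ ,$$
and $\varrho$ counts those which are less than $n$.

\begin{thm}\label{thmsym}
Let $g$ be a newform, $\nu\geq\max(k_g,3)$ an integer, and $\psi$ a Dirichlet character with $\psi(-1)=(-1)^{\nu+1}$. Then $M=\Ad M(g)\otimes[\psi](\nu)$, for which
$$L(M,0)=L(\Sym^2g\otimes\psi\overline\chi_g,\ \nu+k_g-1)\ ,$$
satisfies the weak Beilinson conjecture for mixed motives.
\end{thm}

These $L$-values are absolutely convergent Euler products, so the extensions do not split. Since $c^+(\cE)$ is a determinant of periods of a motive, we also obtain:

\begin{cor}
The $L$-values in theorems \ref{thmtriple} and \ref{thmsym} lie in $\mathcal P[1/\pi]$, where $\mathcal P$ is the ring of periods of Kontsevich and Zagier.
\end{cor}

\begin{ex}
Let $C,C'$ be elliptic curves over $\Q$, and let $\Delta$ be the cusp form of weight $12$ and level one. The theorems apply to $L(f\otimes C\otimes C',k_f)$ for every newform $f$ with $k_f\geq4$, to $L(\Sym^2C,n)$ for $n=4,6,8,\ldots$, and to $L(\Sym^2\Delta,n)$ for $n=24,26,28,\ldots$.
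\end{ex}

\subsection{Earlier work}
Most known cases of the conjecture for modular forms start from Beilinson's Eisenstein symbol \cite{Be2}. They include Rankin--Selberg products at the points where $\varrho=1$ \cite{Be1,BC,KLZ}, and there are related results for spin $L$-functions of genus two \cite{Le}. The Rankin--Selberg classes reach $\Ad M(g)(\nu)$ only for $\nu\leq k_g-1$, a range disjoint from ours. For forms with complex multiplication there are Deninger's results on Hecke characters \cite{Den}. Apart from cases where the $L$-function factorises, we know of no earlier archimedean regulator formula for the values above.

The idea of producing mixed motives from Eisenstein cohomology is due to Anderson and Harder \cite{Ha}; see also \cite{Ca,BaC}. The work closest to ours is that of Sangiovanni Vincentelli and Skinner \cite{SS}, for which we rely on the account in \cite{HKM}. They use Eisenstein classes in the relative \'etale cohomology of $\mathrm{SO}(2,2)\subset\mathrm{SO}(3,2)$ to construct an Euler system for the adjoint motive, and compute its $p$-adic regulator by means of a Coleman primitive. The geometric construction behind theorem \ref{thmsym} is therefore theirs. We add the archimedean computation, and apply it also to Klingen's Eisenstein series, which gives the triple product.

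The integrals which arise are instances of the $\mathrm{SO}_4\times\GL_2$ integral and the doubling integral of \cite{GPR}. The genus one model for $\Theta$ is Beilinson's description of the Eisenstein symbol by real analytic Eisenstein series. We use it in the form given by Brown \cite[\S7]{Br}, where an equivariant primitive is expanded in the Hodge frame and its coefficients are treated as real analytic modular forms.

\section{Modular curves and the Siegel threefold}

\subsection{First definitions}
Let $N\geq3$ be divisible by all levels and conductors. Let $\cY$ be the moduli scheme over $\Q$ of elliptic curves with a symplectic isomorphism from $\mu_N\oplus\Z/N$ to their $N$-torsion. Define $\cS$ in the same way for principally polarised abelian surfaces and $(\mu_N\oplus\Z/N)^2$, and let $\mathcal A\to\cS$ be the universal surface. Then
$$\cY(\C)=\Gamma(N)\backslash\HH\qquad\hbox{and}\qquad\cS(\C)=\Gamma\backslash\HH_2\ ,$$
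where $\Gamma\subset\Spf(\Z)$ is the principal congruence subgroup of level $N$. Taking products gives a closed immersion $\iota:\cZ=\cY\times\cY\to\cS$. We write
$$Z=\begin{pmatrix}\tau&z\\z&t\end{pmatrix}\in\HH_2\ ,\qquad dZ=d\tau\wedge dz\wedge dt\ ,$$
and use coordinates $\tau_1,\tau_2$ on $\cZ$, with imaginary parts $y_1,y_2$.

Let $H$ be the local system given by $H^1$ of the fibres of $\mathcal A$. On $\HH_2$ it has a flat symplectic basis $X_1,X_2,Y_1,Y_2$ with $\langle X_i,Y_i\rangle=1$, and $F^1$ is spanned by
$$e_1=X_1+\tau Y_1+zY_2\ ,\qquad e_2=X_2+zY_1+tY_2\ .$$
Modulo $N$, the Galois group fixes the $Y_i$ and acts on the $X_i$ by the inverse of the cyclotomic character.

The group $\Spf(\R)$ acts on $H$-valued forms by pull-back. For $P\in\GL_2(\R)$, the element $\sm(P):Z\mapsto PZP^t$ acts on column vectors by
\begin{equation}\label{mP}
e\mapsto Pe\ ,\qquad X\mapsto PX\ ,\qquad Y\mapsto(P^t)^{-1}Y\ .
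\end{equation}
For $d$ prime to $N$, choose $\sigma_d\in\SL_2(\Z)$ congruent to $\mathrm{diag}(d^{-1},d)$ modulo $N$. In genus one, $\sigma_d^*X\equiv d^{-1}X$ and $\sigma_d^*Y\equiv dY$, and $f|\sigma_d=\chi_f(d)f$.

\subsection{Periods of modular forms}
Write $f=\sum_\mu\sa_f(\mu)\mu^{(k_f-1)/2}q^\mu$, and let $f^*$ be the newform with conjugate coefficients. Petersson products are taken over $\Gamma(N)\backslash\HH$, without normalising the volume. Put
$$\omega_f=(2\pi i)^{k_f-1}f(\tau)(X+\tau Y)^{k_f-2}d\tau\ ,\qquad Q_f=(4\pi)^{k_f-1}\langle f,f\rangle\ .$$
By the $q$-expansion principle $\omega_f$ is an $E$-rational de Rham class. On our model of $\cY$ it lies in a copy of $M(f^*)$, because the Fricke involution exchanges level structures of type $\mu_N$ and $\Z/N$. Thus $M(f)_\C$ has the Hodge basis
$$w_f=\omega_{f^*}\ ,\qquad w_f'=F_\infty w_f=\overline{\omega_f}\ .$$
Recall that a Betti generator of $[\psi]$ is the Gauss sum $G(\psi)$ times a de Rham generator \cite[\S6]{De}, and that $G(\psi\psi')\sim G(\psi)G(\psi')$.

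\begin{lem}\label{lemperiods}
Poincar\'e duality $M(f)\otimes M(f^*)\to E(1-k_f)$ sends $w_f'\otimes w_{f^*}$ to $\pm Q_f$ times the de Rham generator. The classes $w_f$ and $w_f'/Q_f$ are rational bases of the two Hodge graded pieces of $M(f)_{dR}$. Finally, $w_f\wedge w'_f$ is $D_f$ times a Betti generator, where
$$D_f\sim(2\pi i)^{k_f-1}G(\chi_f)^{-1}Q_f\ .$$
\end{lem}

\begin{proof}
The pairing is $\pm(2\pi i)^{1-k_f}\int\overline{\omega_f}\wedge\omega_f$, and $\langle X+\overline\tau Y,X+\tau Y\rangle=2i\,\im\tau$. This gives the first statement, and hence the second. The third follows from $\det M(f)=[\chi_f](1-k_f)$; see \cite[\S7]{De}.
\end{proof}

\subsection{Local systems}\label{sectlocal}
Fix integers $l\geq m\geq1$ and put $r=l+m$. Let $V\subset H^{\otimes r}$ be the irreducible local system of highest weight $(l,m)$ spanned by the tensors
$$[u,v]=u^{\otimes(l-m)}\otimes(u\otimes v-v\otimes u)^{\otimes m}\qquad\hbox{with }\langle u,v\rangle=0\ .$$
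On $\cZ$ we have $H=H'\oplus H''$, and we write $u=u'+u''$ accordingly. Choose $0\leq j\leq m$ and $\alpha,\beta\geq0$ with $\alpha+\beta=l-m$. Put
$$a=\alpha+m-j\ ,\qquad b=\beta+m-j\ ,\qquad\hbox{so that }\ r=a+b+2j\ .$$
Define a morphism $\iota^*V\to\Sym^aH'\otimes\Sym^bH''(-j)$ by
\begin{equation}\label{branch}
[u,v]\ \mapsto\ (2\pi i)^{-j}\,(u')^\alpha(u'')^\beta\,(u'v''-v'u'')^{m-j}\,\langle u',v'\rangle^j\ .
\end{equation}
It is well defined, since the right-hand side has degree $l-m$ in $u$ and degree $m$ in $u\wedge v$. Both $V$ and \eqref{branch} are given by relative algebraic correspondences over $\Q$ \cite{An}. In particular $H^3(\cS,V)$ is a motive, and a direct summand of $H^{r+3}(\mathcal A^r)$.

\subsection{Differential forms}\label{sectforms}
Let $\mathcal C^\bullet(\cS,V)$ be the complex of smooth $V$-valued forms whose coefficients on $\Spf(\R)$, with all their derivatives, have moderate growth. It is bigraded by adding the type of a form to the Hodge type of its values, and so has filtrations $F$ and $\overline F$. The Dolbeault complex with these growth conditions is a fine resolution of the canonical extension of an automorphic vector bundle \cite{Harr}, \cite[\S\S2--3]{Su}. By the comparison with the logarithmic de Rham complex \cite[Ch.~VI]{FC}, it follows that $\mathcal C^\bullet(\cS,V)$ computes $H^\bullet(\cS,V)$ with both filtrations, and that $d$ is strict for each. The same holds on $\cZ$, and the cone of $\iota^*$ computes relative cohomology. We also need the fact \cite[Theorem VI.5.5]{FC} that
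\begin{equation}\label{jumps}
\mathrm{gr}_F^pH^\bullet(\cS,V)=0\qquad\hbox{unless}\qquad p\in\{0,\ m+1,\ l+2,\ r+3\}\ .
\end{equation}

\begin{defn}
Let $\theta$ be a $V$-valued $2$-form on $\HH_2$ or on $\HH\times\HH$. Restrict it to $\HH\times\HH$, apply \eqref{branch}, and expand the result in $e_i,\overline e_i,d\tau_i,d\overline\tau_i$. We denote by $\tp(\theta)$ the coefficient of $(2\pi i)^{a+b+2}e_1^ae_2^b\,d\tau_1\wedge d\tau_2$.
\end{defn}

This is the component of type $(r+2-j,j)$, so $\tp$ vanishes on $\overline F^{m+1}$. It takes pull-back by $\SL_2(\R)^2$ to the slash action of weights $a+2$ and $b+2$.

Let $g,h$ be newforms of weights $a+2$ and $b+2$, and put
$$B=M(g)\otimes M(h)(-j)\ .$$
Apply \eqref{branch} and then the dual of the inclusion of $M(g^*)\otimes M(h^*)$ in compactly supported cohomology. This defines a morphism $H^2(\cZ,\iota^*V)\to B$. Let $\phi:B_\C\to\C$ be the coefficient of $w_g\otimes w_h$ in the Hodge basis. It is computed by pairing with $\overline{w_g\otimes w_h}$, so that for closed $\theta\in\mathcal C^2(\cZ,\iota^*V)$,
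\begin{equation}\label{phi}
\phi(\theta)=\frac{\langle\tp(\theta),\,g^*\otimes h^*\rangle}{\langle g,g\rangle\langle h,h\rangle}\ .
\end{equation}

\section{Primitives of Eisenstein series}

We treat two cases in parallel.
\begin{itemize}
\item[(K)] Let $\mathsf f\in S_{l+3}(\Gamma(N))$, and let $\mathbf P$ be the Klingen parabolic subgroup, which stabilises the line spanned by $Y_2$.
\item[(S)] Let $l=m$ and $\mathsf f=1$, and let $\mathbf P$ be the Siegel parabolic subgroup, which stabilises the plane spanned by $Y_1,Y_2$.
\end{itemize}

\subsection{A homotopy}
Consider the closed holomorphic form
$$\omega=(2\pi i)^{r+3}\,\mathsf f(\tau)\,[e_1,e_2]\,dZ\ .$$
It is defined for all complex symmetric $Z$, subject only to $\im\tau>0$ in case (K). Put $\rho=\det(\im Z)/\im\tau$. For $Z\in\HH_2$ and $0\leq\lambda\leq1$, set
$$\Phi_\lambda(Z)=\begin{pmatrix}\tau&z\\z&t-2i\lambda\rho\end{pmatrix}\ \hbox{ in case (K)},\qquad\Phi_\lambda(Z)=(1-\lambda)Z+\lambda\overline Z\ \hbox{ in case (S)}.$$
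Pulling back the coefficients of $\omega$ in the flat basis, define
$$\omega'=\Phi_1^*\omega\ ,\qquad\eta=-\int_0^1\big(\partial_\lambda\lrcorner\,\Phi^*\omega\big)\,d\lambda\ .$$

\begin{lem}\label{lemhomotopy}
We have $d\eta=\omega-\omega'$ and $\omega'\in\overline F^{m+1}$. The operations $\omega\mapsto\omega'$ and $\omega\mapsto\eta$ commute with pull-back by $\mathbf P(\R)$.
\end{lem}

\begin{proof}
The first statement is the homotopy formula. In case (S) we have $\omega'=\pm\overline\omega$, and $\mathbf P(\R)$ acts by real affine maps, which commute with $\Phi_\lambda$.

In case (K), an element of $\mathbf P(\R)$ transforms $(\tau,z)$ independently of $t$, sends $t$ to $c^2t$ plus a function of $(\tau,z)$, and multiplies $\rho$ by the same constant $c^2$. It therefore commutes with $\Phi_\lambda$. The vector $v=e_2-(\im z/\im\tau)e_1$ satisfies $v-\overline v=2i\rho Y_2$. Hence
$$[e_1,e_2-2i\rho Y_2]=[e_1,\overline v]\ ,$$
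which has type $(l,m)$. Since $\partial\rho/\partial t=1/2i$, the form $d\tau\wedge dz\wedge d(t-2i\rho)$ has type $(2,1)$. So $\omega'$ has type $(l+2,m+1)$.
\end{proof}

\subsection{Exponents}
Fix a prime $p\nmid N$. The spherical Hecke algebra of $\Spf(\Q_p)$ acts on automorphic forms for $\Gamma$ and on the motive $H^3(\cS,V)$. Suppose that a character of this algebra has Satake parameters of absolute values $p^{\pm x_1},p^{\pm x_2}$ with $x_1\geq x_2\geq0$. We call $(x_1,x_2)$ its \emph{exponent}. The trivial representation has exponent $(2,1)$. The classification of the unitary dual \cite{ST} implies that
\begin{equation}\label{unitary}
x_1<2\quad\hbox{for every other irreducible unitary spherical representation.}
\end{equation}

\subsection{Summation}\label{sectsum}
Let $\theta$ be one of $\omega,\omega',\eta$. In case (K), choose $\gamma_0\in\Spf(\Z)$, which singles out a one-dimensional cusp, and form
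\begin{equation}\label{EisK}
\sum_{\gamma\in(\Gamma\cap\mathbf P)\backslash\Gamma\gamma_0}\gamma^*(\rho^s\theta)\ \Big|_{s=0}\ .
\end{equation}

In case (S), it follows from \eqref{mP} and lemma \ref{lemhomotopy} that $\gamma^*\theta$, for $\gamma\in\Spf(\R)$, depends only on the Lagrangian $2$-vector $\Lambda=\gamma^*(Y_1\wedge Y_2)$. Calling it $\theta_\Lambda$, we have
\begin{equation}\label{homog}
\theta_{d\Lambda}=d^{-m-3}\theta_\Lambda\qquad\hbox{for }d\in\R^\times\ .
\end{equation}
The zero-dimensional cusps are the classes $\pm\Lambda$ modulo $N$ with $\Lambda$ primitive and integral. Choose a function $\varphi$ of $\Lambda$ modulo $N$ with $\varphi(-\Lambda)=(-1)^{m+3}\varphi(\Lambda)$, and form
\begin{equation}\label{EisS}
\sum_{\pm\Lambda\ \mathrm{primitive}}\varphi(\Lambda)\,\theta_\Lambda\ .
\end{equation}
In both cases, denote the series made from $\omega,\omega',\eta$ by $\Omega,\Omega',\Theta$ respectively.

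\begin{prop}\label{propEis}
These series define elements of $\mathcal C^\bullet(\cS,V)$ which satisfy
$$d\Theta=\Omega-\Omega'\ ,\qquad d\Omega=0\ ,\qquad\Omega\in F^{r+3}\ ,\qquad\Omega'\in\overline F^{m+1}\ .$$
In case (K), the constant term of $\Omega$ is $\gamma_0^*\omega$ at the chosen one-dimensional cusp, and zero at the others. In case (S), its constant term at the cusp $\pm\Lambda$ is $\varphi(\Lambda)\omega_\Lambda$.
\end{prop}

\begin{proof}
In case (S), $\Omega$ is a Siegel Eisenstein series of weight $m+3\geq4$. All three series converge absolutely, with exponent $(m+2,m+1)$, and the assertions follow term by term.

In case (K), $\sm(\mathrm{diag}(1,c))$ multiplies $\rho^s\theta$ by $c^{m+3+2s}$ for $c>0$, while the square root of the modulus character is $c^2$. So the coefficients of \eqref{EisK} are Eisenstein series induced from $\mathsf f$ at the point $m+1+2s$. At $s=0$ their exponent is $(m+1,0)$, by Deligne's bound for the eigenvalues of $\mathsf f$. They converge absolutely if $m\geq2$, and we again argue term by term.

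Let $m=1$. The series continue meromorphically in $s$. A pole at $s=0$ would have a square-integrable residue \cite[IV.3.11]{MW} of exponent $(2,0)$, contrary to \eqref{unitary}. So their values at $s=0$ are automorphic forms. The same applies to the series made from $d\log\rho\wedge\theta$. The identity
$$d(\rho^s\theta)=\rho^sd\theta+s\rho^s\,d\log\rho\wedge\theta$$
then gives the two differential equations at $s=0$. The conditions on types are preserved by continuation, and in particular $\Omega$ is holomorphic. Its constant term at a one-dimensional cusp is the stated one, plus a term which scales by $c^{2-(m+1)}$ in place of $c^{m+3}$. The constant term of a holomorphic form is a function of $\tau$ times $[e_1,e_2]\,dZ$, which scales by $c^{m+3}$. The extra term is therefore zero.
\end{proof}

\section{Eisenstein motives}

Let $\cN\subset H^3(\cS,V)_\C$ be the sum of the generalised Hecke eigenspaces of exponent $(m+1,0)$ in case (K), and of exponent $(m+2,m+1)$ in case (S). It contains the classes of all the forms $\Omega$ and $\overline\Omega$.

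\subsection{The boundary}

\begin{lem}\label{lemdim}
In case (K), $\dim\cN$ is at most $2\dim S_{l+3}(\Gamma(N))$ times the number of one-dimensional cusps. In case (S), it is at most the number of zero-dimensional cusps.
\end{lem}

\begin{proof}
Interior classes are represented by square-integrable harmonic forms. By \eqref{unitary}, $\cN$ therefore injects into the cohomology of the Borel--Serre boundary $\partial$. The latter is covered by the Klingen faces $\partial_K$ and the Siegel faces $\partial_S$, which meet in the corners $\partial_0$. There is an exact sequence of Hecke modules
\begin{multline}\label{MV}
H^2(\partial_K)\oplus H^2(\partial_S)\To H^2(\partial_0)\To H^3(\partial)\\ \To H^3(\partial_K)\oplus H^3(\partial_S)\To H^3(\partial_0)\ .
\end{multline}
The cohomology of a face with nilradical $\mathfrak n$ is the sum of the $H^i(\Gamma(N),H^q(\mathfrak n,V))$ for $i=0,1$. By Kostant's theorem, the $\SL_2$-modules $H^q(\mathfrak n,V)$ are as follows:
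$$\begin{array}{c|cccc}
q&0&1&2&3\\ \hline
\mathfrak n_K&\Sym^m&\Sym^{l+1}&\Sym^{l+1}&\Sym^m\\
\mathfrak n_S&\Sym^{l-m}&\Sym^{r+2}&\Sym^{r+2}&\Sym^{l-m}
\end{array}$$
The resulting Hecke modules are parabolically induced. The cuspidal part of $H^3(\partial_K)$ has exponent $(m+1,0)$, and that of $H^3(\partial_S)$ has $x_1=x_2$. The non-cuspidal parts, and the cohomology of $\partial_0$, have exponent $(l+2,m+1)$. This proves the bound in case (K).

For case (S), recall that $H^1(\Gamma(N),\Sym^k)$ surjects onto the cohomology of the cusps when $k>0$, with kernel the cuspidal part. Each corner contributes two lines to $H^2(\partial_0)$, namely $H^1(\Z,H^1(\mathfrak n_K,V))$ and $H^1(\Z,H^1(\mathfrak n_S,V))$. So the first map in \eqref{MV} is surjective. A class in $\cN$ is thus determined by its components $c^i_K$ and $c^i_S$ in $H^i(\Gamma(N),H^{3-i}(\mathfrak n,V))$. As these are not cuspidal, they are determined by their restrictions to the corners. On one of the two lines in $H^3$ of a corner $c^1_S$ must agree with $c^0_K$, and on the other $c^1_K$ must agree with $c^0_S$. But $c^0_K=0$ since $m>0$. The class is therefore determined by $c^0_S$, which is one number for each zero-dimensional cusp.
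\end{proof}

\subsection{Residues}
Write $\Lambda_0=(X_1+X_2)\wedge(Y_2-Y_1)$. From now on we make the following choices.
\begin{itemize}
\item[(K)] Let $f$ be a newform of weight $l+3$, and let $\mathsf f$ be obtained from $f$ by deleting the terms $q^\mu$ with $(\mu,N)>1$. After replacing $N$ by a power of itself, $\mathsf f$ has level $N$ and character $\chi_f$. Let $\gamma_0=\sm\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.
\item[(S)] Let $\psi(-1)=(-1)^{m+3}$. Put $\varphi(d\Lambda_0)=\psi(d)$ for $d\in(\Z/N)^\times$, and $\varphi=0$ on all other classes.
\end{itemize}

\begin{prop}\label{propA}
The class of $\Omega$ lies in $A_\C$ for a submotive $A\subset H^3(\cS,V)$. In case (K), $A\cong M(f^*)(-m-1)$ and $\Omega$ corresponds to $\pm Nw_{f^*}$. In case (S), $A\cong[\overline\psi](-2m-3)$ and $G(\psi)\Omega$ is a de Rham generator.
\end{prop}

\begin{proof}
Choose a smooth toroidal compactification of $\cS$ over $\Q$. The scheme $\mathcal A$ extends over it to a semi-abelian scheme $\cG$ \cite[Ch.~IV]{FC}.

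\emph{Case (K).} Each one-dimensional cusp gives a boundary stratum $D$ of codimension one, over which $\cG$ is an extension of an elliptic curve by a torus $T$ of rank one. The elliptic curve and the class of the extension define a finite map from $D$ to the universal elliptic curve $\mathcal U\to\cY$. This gives a dominant map $\pi_D:\cG^l|_D\to\mathcal U^{l+1}$.

Take the residue along the divisor $\cG^r|_D$ of $\cG^r$. Restrict to the subgroup $\cG^l|_D\times T^m$ in which the second member of each of the $m$ antisymmetrised pairs lies in $T$. Then take the residue at the origin in each copy of $T\cong\mathbb G_m$. We obtain
$$\Res_D:H^3(\cS,V)\To H^{l+2}(\cG^l|_D)(-m-1)\ .$$
Near the standard cusp, $e^{2\pi it/N}$ is a local equation for $D$. The sections $e_1,e_2$ are the differentials $du,dv$ of coordinates on the fibres, and $T$ is the locus $u=0$ with coordinate $e^{2\pi iv}$. For any cusp form $\mathsf f$ and any cusp, proposition \ref{propEis} therefore gives
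$$\Res_D\,\Omega=\pm N(2\pi i)^{l+2}\,\mathsf f(\tau)\,d\tau\wedge dz\wedge du_1\wedge\ldots\wedge du_l=\pm N\pi_D^*\omega_{\mathsf f}$$
at the chosen cusp, while the residues along the other divisors $\cG^r|_{D'}$ vanish.

A non-zero logarithmic holomorphic form has non-zero cohomology class. Hence $\pi_D^*$ is injective on the cuspidal part of $H^1(\cY,\Sym^{l+1})$, which has Hodge types $(l+2,0)$ and $(0,l+2)$. By lemma \ref{lemdim}, the classes $\Omega$ and $\overline\Omega$, for varying $\mathsf f$ and varying cusps, span $\cN$. Moreover the maps $\Res_D$ identify $\cN$ with the sum over $D$ of these cuspidal parts.

The Satake parameters occurring in $\cN$ are a root of unity times $p^{m+1}$, and the ratio of the two Frobenius eigenvalues of a cusp form. Their Galois conjugates have the same exponent, by Deligne's bound. So $\cN$ is cut out by Hecke operators with rational coefficients, and is the realisation of a submotive.

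At the standard cusp, $T[N]$ is the second copy of $\mu_N$ in the level structure, which splits $T$ since $N\geq3$. The elliptic curve inherits the first copy of $\mu_N\oplus\Z/N$. So $D$, $\pi_D$ and $\Res_D$ are defined over $\Q$. The same is true at our chosen cusp, because $\gamma_0$ acts on $\cS$ over $\Q$. The part of $\cN$ with no residue along the union of the other divisors is thus a submotive, isomorphic to the cuspidal part of $H^1(\cY,\Sym^{l+1})(-m-1)$. Finally, an $E$-linear combination of degeneracy maps embeds $M(f^*)$ in $H^1(\cY,\Sym^{l+1})$ and sends $w_{f^*}=\omega_f$ to $\omega_{\mathsf f}$. This defines $A$.

\emph{Case (S).} At a zero-dimensional stratum, $\cG$ is a torus $T$ of rank two. The triple residue maps $H^3(\cS,V)$ to $H^r(T^r)(-3)$, twisted by the sign character of the three branches of the boundary. This character is $\det\Sym^2X^*(T)=(\det X^*(T))^3$, so the residue lies in the line $(\det X^*(T))^{m+3}(-2m-3)$. A generator of $\det X^*(T)$ determines a vector $\Lambda$ modulo $N$, compatibly with the Galois action, and the residue of \eqref{EisS} for $\theta=\omega$ is then $\pm N^3\varphi(\Lambda)$.

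By lemma \ref{lemdim}, the classes $\Omega$ for varying $\varphi$ span $\cN$. Their Satake parameters are roots of unity times powers of $p$, so $\cN$ is again a submotive. The residues identify it with the Artin motive of all functions $\varphi$, twisted by $-2m-3$. Every term of $\Lambda_0$ is of the form $X_i\wedge Y_k$, so Galois acts on $\Lambda_0$ modulo $N$ by the inverse of the cyclotomic character. Geometric Frobenius at a prime $p'\nmid N$ therefore multiplies our function $\varphi$ by $\overline\psi(p')$. Hence $\varphi$ is a Betti generator of a copy of $[\overline\psi]$, and $G(\psi)\varphi$ is a de Rham generator.
\end{proof}

\section{An extension and its regulator}

With $A$ and $B$ as above, define
\begin{equation}\label{Rdef}
R=\frac{\langle\tp(\Theta),\,g^*\otimes h^*\rangle}{\langle g,g\rangle\langle h,h\rangle}\ .
\end{equation}

\begin{prop}\label{propreg}
There is an extension $\cE$ of $E(0)$ by $\Hom(A,B)$ whose element $x$, defined in \eqref{xdef}, satisfies $\phi(x(\Omega))=\pm R$.
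\end{prop}

\begin{proof}
Since $\cZ$ is an affine surface, $H^3(\cZ,\iota^*V)=0$, and there is an exact sequence of motives
$$H^2(\cS,V)\To H^2(\cZ,\iota^*V)\To H^3(\cS,\cZ;V)\To H^3(\cS,V)\To0\ .$$
Let $B_0$ be the image of $H^2(\cS,V)$ in $B$. If $B_0$ had a component of type $(r+2-j,j)$, then both $j$ and $r+2-j$ would occur in the list \eqref{jumps}. As $j\leq m$, this forces $j=0$. But $r+2$ is not in the list, because $m\geq1$. Hence $\phi$ vanishes on $B_0$. By semisimplicity there is a projector of $B$ with kernel $B_0$, and composing with it does not change $\phi$. Push out the sequence along the resulting map to $B$, and pull it back to $A$. We obtain
$$0\To B\To\mathcal X\To A\To0\ .$$
Let $\cE\subset\Hom(A,\mathcal X)$ be the inverse image of the scalars $E(0)\subset\Hom(A,A)$.

Represent relative classes by pairs $(\theta_3,\theta_2)$ with $\theta_3$ closed on $\cS$ and $\iota^*\theta_3=d\theta_2$. Since $\Omega$ is a holomorphic $3$-form, $\iota^*\Omega=0$. So $(\Omega,0)$ is a lift of the class of $\Omega$ to $F^{r+3}\mathcal X_\C$. It is the only one, as $F^{r+3}B=0$, and therefore equals $\xi(\Omega)$.

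By strictness, $\iota^*\Omega'=d\vartheta$ for some $\vartheta\in\overline F^{m+1}\mathcal C^2(\cZ,\iota^*V)$. By proposition \ref{propEis}, $(\Omega',\vartheta)$ is a lift of the same class to $\overline F^{m+1}\mathcal X_\C$. So is $(F_\infty\xi)(\Omega)$. These two lifts differ by an element of $\overline F^{m+1}B_\C$, on which $\phi$ vanishes. Finally,
$$(\Omega',\vartheta)-(\Omega,0)=-(d\Theta,\iota^*\Theta)+(0,\ \iota^*\Theta+\vartheta)\ ,$$
and the first term on the right is a coboundary. Thus $\phi(x(\Omega))=\pm\phi(\iota^*\Theta+\vartheta)$. Now apply \eqref{phi}, and note that $\tp(\vartheta)=0$.
\end{proof}

It remains to compute $R$. A superscript $N$ on an $L$-function means that the Euler factors at primes dividing $N$ are omitted. We only evaluate $L$-functions to the right of the centre, where these factors lie in $E^\times$.

\section{Triple products}

Let $f,g,h,n$ be as in theorem \ref{thmtriple}. We take case (K), with
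\begin{gather*}
l=k_f-3\ ,\qquad m=2n+1-k_f-k_g-k_h\ ,\qquad j=n+1-k_g-k_h\ ,\\
\alpha=k_f+k_g-2-n\ ,\qquad\beta=k_f+k_h-2-n\ .
\end{gather*}
Then $m-j=n-k_f$ and $\alpha+\beta=l-m$, so the hypotheses of the theorem give the inequalities required in \S\ref{sectlocal}. We have $a=k_g-2$, $b=k_h-2$ and $n=a+b+j+3$.

\subsection{The integrand}

\begin{lem}\label{lemtopK}
Let $P=\left(\begin{smallmatrix}c&d\\c'&d'\end{smallmatrix}\right)\in\SL_2(\Z)$. Then
\begin{multline*}
\tp(\sm(P)^*\eta)=\pm\Be(j+1,m-j+1)\,c^{\alpha+j+1}d^{\beta+j+1}\\
\times\Big(\frac{4\pi y_1y_2}{c^2y_1+d^2y_2}\Big)^{j+1}\mathsf f(c^2\tau_1+d^2\tau_2)\ ,
\end{multline*}
where $\Be$ is the beta function and the sign is independent of $P$.
\end{lem}

\begin{proof}
By definition,
$$\eta=\pm(2\pi i)^{r+3}\,2i\rho\,\mathsf f(\tau)\Big(\int_0^1[e_1,e_2-2i\lambda\rho Y_2]\,d\lambda\Big)\,d\tau\wedge dz\ .$$
Pull back by $\sm(P)$ and restrict to $\HH\times\HH$. Then $\tau=c^2\tau_1+d^2\tau_2$ and $z=cc'\tau_1+dd'\tau_2$. Hence $d\tau\wedge dz=cd\,d\tau_1\wedge d\tau_2$ and $\rho=y_1y_2/(c^2y_1+d^2y_2)$. By \eqref{mP}, the bracket becomes $[u,v]$, where
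$$u=ce_1+de_2\ ,\qquad v=c'e_1+d'e_2-2i\lambda\rho\,(cY_2-dY_1)\ .$$
Thus $\langle u',v'\rangle=2i\lambda\rho\,cd$. Modulo $\overline e_1,\overline e_2$ we have $Y_k\equiv e_k/2iy_k$, and so
$$u'v''-v'u''=e_1e_2-2i\lambda\rho\,(c^2e_1Y_2+d^2Y_1e_2)\equiv(1-\lambda)\,e_1e_2\ .$$
Substitute into \eqref{branch}, integrate in $\lambda$, and use $r+3-j=(a+b+2)+(j+1)$.
\end{proof}

\subsection{Unfolding}

\begin{lem}\label{lemEuler}
For $\mathrm{Re}\,s>1$ we have
$$\sum_{\mu,c,d}\frac{\chi_f\chi_h(c)\,\chi_f\chi_g(d)\,\sa_f(\mu)\sa_g(\mu c^2)\sa_h(\mu d^2)}{(\mu c^2d^2)^{s}}=\frac{L^N(f\otimes g\otimes h,\ s+\frac{k_f+k_g+k_h-3}{2})}{L^N(\Sym^2f\otimes\chi_g\chi_h,\ 2s+k_f-1)}\ ,$$
where $\mu,c,d$ run over positive integers prime to $N$ with $(c,d)=1$.
\end{lem}

\begin{proof}
Both sides are Euler products. Fix a prime not dividing $N$, and let $U,U',U''$ be two-dimensional spaces carrying the unitary Satake classes of $f,g,h$. The space $W=U'\otimes U''$ is orthogonal, with similitude character $\epsilon=\det U'\otimes\det U''$. The three quadratic $\mathrm O(W)$-invariants on $U\otimes W$ cut out a variety of dimension five, and so form a regular sequence. The theory of spherical harmonics \cite{Ho} therefore gives
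$$\Sym(U\otimes W)\ \cong\ \Sym(\Sym^2U\otimes\epsilon)\otimes\bigoplus_{i,k\geq0}\Sym^iU\otimes(\det U)^k\otimes W_{[i+k,k]}\ ,$$
where $W_{[i+k,k]}$ is the irreducible representation of $\mathrm O(W)$ attached to the partition $(i+k,k)$, placed in degree $i+2k$. For $k=0$ it is $\Sym^iU'\otimes\Sym^iU''$. For $k>0$ it is the sum of
$$\Sym^{i+2k}U'\otimes\Sym^iU''\otimes(\det U'')^k$$
and the same expression with $U'$ and $U''$ exchanged. Taking graded traces gives the identity of Euler factors.
\end{proof}

\begin{prop}\label{propRK}
We have
$$R\,Q_gQ_h=\pm\,C\,\frac{L^N(f\otimes g\otimes h,n)}{L^N(\Sym^2f\otimes\chi_g\chi_h,\ k_f+m+1)}\ ,$$
where $C=N^2\,\Gamma(n)\,\Be(j+1,m-j+1)\,\Be(a+j+2,b+j+2)\in\Q^\times$.
\end{prop}

\begin{proof}
The map $\gamma\mapsto\gamma^*Y_2$ identifies the cosets in \eqref{EisK} with the primitive vectors $\delta\equiv Y_2-Y_1$ modulo $N$. The components $\delta'$ and $\delta''$ are both non-zero. Write them as $d$ and $c$ times primitive vectors, with $c,d>0$. Then $c,d$ are coprime to each other and to $N$, and each such pair gives exactly one orbit of $\Gamma(N)^2$.

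Complete $(c,d)$ to a matrix $P$ as in lemma \ref{lemtopK}, and put $\gamma_1=\sm(P)\cdot(\sigma_d^{-1},\sigma_c^{-1})$. Modulo $N$ we have
$$\gamma_1^*Y_2\equiv\gamma_0^*Y_2\ ,\qquad\gamma_1^*X_1\equiv cd\,\gamma_0^*X_1\ ,\qquad\gamma_1^*Y_1\equiv(cd)^{-1}\gamma_0^*Y_1\pmod{\gamma_0^*Y_2}\ .$$
So the orbit is represented by $\gamma=\gamma_2\gamma_1$, where $\gamma_2\in\mathbf P(\Z)$ fixes $Y_2$ and has $\SL_2$-component congruent to $\sigma_{cd}$. By lemma \ref{lemhomotopy}, $\gamma^*(\rho^s\eta)=\chi_f(cd)\gamma_1^*(\rho^s\eta)$. Moving $(\sigma_d^{-1},\sigma_c^{-1})$ onto $g^*\otimes h^*$ gives a further factor $\chi_g(d)\chi_h(c)$.

The stabiliser of $cY_2-dY_1$ in $\Gamma(N)^2$ consists of the translations by $(N\Z)^2$. For $\mathrm{Re}\,s$ large we may therefore unfold the Petersson product in \eqref{Rdef}, and integrate over the real parts of $\tau_1,\tau_2$. This gives a factor $N^2$, and pairs the term $q^\mu$ of $\mathsf f$ with the terms $q^{\mu c^2}$ of $g^*$ and $q^{\mu d^2}$ of $h^*$. Substituting $t_1=4\pi\mu c^2y_1$ and $t_2=4\pi\mu d^2y_2$, the remaining integral is
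\begin{multline*}
\int_0^\infty\!\!\int_0^\infty\Big(\frac{y_1y_2}{c^2y_1+d^2y_2}\Big)^{j+1+s}y_1^ay_2^b\,e^{-4\pi\mu(c^2y_1+d^2y_2)}\,dy_1dy_2\\
=\frac{\Gamma(n+s)\,\Be(a+j+2+s,\ b+j+2+s)}{(4\pi\mu)^{n+s}\,c^{2(a+j+2+s)}\,d^{2(b+j+2+s)}}\ .
\end{multline*}
Including the powers from lemma \ref{lemtopK} and from the normalisation of the Fourier coefficients, the total exponent of $c$ is
$$(\alpha+j+1)+(a+1)-2(a+j+2+s)=-(m+2+2s)\ .$$
The same holds for $d$, and the exponent of $\mu$ is half of this. We obtain the series of lemma \ref{lemEuler} at $s+(m+2)/2$. Both sides are holomorphic at $s=0$, since $m\geq1$. The remaining factor $(4\pi)^{j+1-n}/\langle g,g\rangle\langle h,h\rangle$ equals $1/Q_gQ_h$.
\end{proof}

\subsection{Proof of theorem \ref{thmtriple}}
By proposition \ref{propA} and duality, $\Hom(A,B)$ is the motive $M=M(f)\otimes M(g)\otimes M(h)(n)$, because $k_f+m-j=n$. Let $\cE$ and $x$ be as in proposition \ref{propreg}. Let $x_0$ be the coefficient of $w_f'w_gw_h$ in $x$. By lemma \ref{lemperiods},
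\begin{equation}\label{x0K}
R\sim x_0\,Q_f\ .
\end{equation}
By \eqref{range}, $F^0M_\C$ is spanned by $w_fw_gw_h$, $w_fw_g'w_h$ and $w_fw_gw_h'$. The other five vectors of the Hodge basis form a basis of $M_\C/F^0$. Their wedge product $\varpi$ is $Q_f^4Q_g^3Q_h^3$ times a rational generator, again by lemma \ref{lemperiods}.

Let $y$ run over the Hodge basis of $M(g)\otimes M(h)$, and put $b_y=(1+F_\infty)(w_f\otimes y)$. These four vectors form a basis of $M_B^+\otimes\C$. Modulo $F^0$, three of them are, up to sign, members of our basis of $M_\C/F^0$. The fourth is $w_fw_g'w_h'\pm w_f'w_gw_h$. Since $F_\infty x=-x$, it follows that
$$x\wedge\bigwedge\nolimits_yb_y=\pm2x_0\,\varpi\ .$$
To compare the $b_y$ with a rational basis, write $w_f=\pi^+\gamma^++\pi^-\gamma^-$, where $\gamma^\pm$ generate $M(f)_B^\pm$. Then $\pi^+\pi^-\sim D_f$. Both eigenspaces of $F_\infty$ on $M(g)_B\otimes M(h)_B$ have dimension two. So the map $y\mapsto b_y$ has determinant $\sim(2\pi i)^{-4n}D_f^2$ in Betti bases. The wedge product of the $y$ is $D_g^2D_h^2$ times a Betti generator. Putting $\chi=\chi_f\chi_g\chi_h$, we deduce from \eqref{cplus} and \eqref{x0K} that
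\begin{equation}\label{cK}
c^+(\cE)\ \sim\ \frac{(2\pi i)^{4n}\,x_0\,Q_f^4Q_g^3Q_h^3}{(D_fD_gD_h)^2}\ \sim\ R\,Q_gQ_h\cdot(2\pi i)^{2m+4}\,G(\chi)^2\,Q_f\ .
\end{equation}

We now use the theorem of Sturm and Schmidt \cite{St,Sch}, in the normalisation of \cite[\S2.2]{LZ}. If $k_f<s\leq2k_f-2$ is an integer and $(-1)^s=\chi'(-1)$, then
$$L(\Sym^2f\otimes\chi',s)\ \sim\ (2\pi i)^{2(s-k_f+1)}\,G(\chi'\chi_f)^2\,Q_f\ .$$
It applies to $\chi'=\chi_g\chi_h$ and $s=k_f+m+1=2n+2-k_g-k_h$, since $1\leq m\leq k_f-3$. The last three factors of \eqref{cK} therefore cancel the denominator in proposition \ref{propRK}, and $c^+(\cE)\sim L(f\otimes g\otimes h,n)$. \qed

\section{Symmetric squares}

Let $g,\psi,\nu$ be as in theorem \ref{thmsym}. We take case (S), with
$$h=g^*\ ,\qquad l=m=\nu-2\ ,\qquad j=\nu-k_g\ ,\qquad\alpha=\beta=0\ ,\qquad a=b=k_g-2\ .$$

\subsection{The integrand}
Put $\kappa=4y_1y_2/|\tau_1+\tau_2|^2$ and $K=(\tau_1+\tau_2)^{-k_g}\kappa^{j+1}$.

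\begin{lem}\label{lemtopS}
We have $\tp(\eta_{\Lambda_0})=\pm(2\pi i)^{j+1}\,\Be(j+1,j+2a+3)\,K$.
\end{lem}

\begin{proof}
Let $\gamma_1\in\Spf(\Z)$ be defined by
$$\gamma_1^*:\ (X_1,X_2,Y_1,Y_2)\ \mapsto\ (-Y_1,\ X_2,\ X_1+X_2,\ Y_2-Y_1)\ ,$$
so that $\eta_{\Lambda_0}=\gamma_1^*\eta$. It sends $\iota(\tau_1,\tau_2)$ to the point
$$Z=\frac1{\tau_1+\tau_2}\begin{pmatrix}-1&-\tau_2\\-\tau_2&\tau_1\tau_2\end{pmatrix}\ .$$
This point lies on the quadric $\mathsf q=0$, where $\mathsf q=\tau t-z^2-z$, and satisfies $4\det(\im Z)=\kappa$. The polynomial $\mathsf q(\Phi_\lambda(Z))$ is quadratic in $\lambda$, vanishes at $0$ and $1$, and has leading coefficient $\det(\overline Z-Z)=-\kappa$. Hence
\begin{equation}\label{qlambda}
\mathsf q(\Phi_\lambda(Z))=\lambda(1-\lambda)\kappa\ .
\end{equation}

Let $u,v$ be the images under $\gamma_1^*$ of the values of $e_1,e_2$ at a complex symmetric matrix with entries $\tau,z,t$. Then $u'=\tau X_1-(1+z)Y_1$ and $v'=zX_1-tY_1$, so $\langle u',v'\rangle=-\mathsf q$. At $\Phi_\lambda(Z)$, the value of $e_k$ is $(1-\lambda)e_k(Z)+\lambda\overline{e_k(Z)}$. Since $\gamma_1^*$ takes $e_1(Z)\wedge e_2(Z)$ to $-(\tau_1+\tau_2)^{-1}e_1\wedge e_2$, we have there
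$$u'v''-v'u''\equiv-(1-\lambda)^2(\tau_1+\tau_2)^{-1}e_1e_2\pmod{\overline e_1,\overline e_2}\ .$$

The part of type $(2,0)$ of $\partial_\lambda\lrcorner\,\Phi^*dZ$ is $(1-\lambda)^2$ times the contraction of $dZ$ with the vector $\overline Z-Z$. Now $dZ=\tau^{-1}d\tau\wedge dz\wedge d\mathsf q$, and $d\mathsf q(\overline Z-Z)=\kappa$ by \eqref{qlambda}. On the quadric, this part is therefore
$$\pm(1-\lambda)^2\kappa\,\tau^{-1}d\tau\wedge dz=\pm(1-\lambda)^2\kappa\,(\tau_1+\tau_2)^{-2}\,d\tau_1\wedge d\tau_2\ .$$
Substituting into \eqref{branch} gives $\pm(2\pi i)^{j+1}K\int_0^1\lambda^j(1-\lambda)^{j+2a+2}d\lambda$.
\end{proof}

\subsection{Unfolding}

\begin{prop}\label{propRS}
With $M$ as in theorem \ref{thmsym},
$$R\,Q_g\ \sim\ (2\pi i)^{\nu+1}\,\frac{L(M,0)}{L(\psi,\nu+1)\,L(\psi^2,2\nu)}\ .$$
\end{prop}

\begin{proof}
We have $\Lambda_0=X_2\wedge Y_2-X_1\wedge Y_1+X_1\wedge Y_2+Y_1\wedge X_2$. A Lagrangian $2$-vector in which $X_2\wedge Y_2$ has coefficient $d\neq0$ is uniquely of the form $\Lambda=d\,(1,\sigma)^*\Lambda_0$, with $\sigma\in\SL_2(\R)$. It is integral if and only if $d$ and the matrix $P=d\sigma$ are integral, and it is then primitive if and only if $P$ is. It is congruent to a unit multiple of $\Lambda_0$ if and only if $(d,N)=1$ and $P$ lies in
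$$\mathcal M_d=\{P\in M_2(\Z):\ \det P=d^2,\ P\equiv\mathrm{diag}(d,d)\bmod N\}\ .$$
By \eqref{homog}, dropping the condition of primitivity multiplies \eqref{EisS} by $L^N(\psi,\nu+1)$. Hence
$$L^N(\psi,\nu+1)\,\tp(\Theta)=\sum_{d>0,\ (d,N)=1}\frac{\psi(d)}{d^{\nu+1}}\sum_{P\in\mathcal M_d}\tp(\eta_{\Lambda_0})\big|(1,P/d)\ .$$
Take the Petersson product with $h^*=g$ in the variable $\tau_2$, and unfold. Since $\mathcal M_d/d$ is stable under inversion, $g$ is replaced by
$$\sum_{P\in\Gamma(N)\backslash\mathcal M_d}g\big|(P/d)=d\,\overline\chi_g(d)\,\sa_g(d^2)\,g\ .$$
Here we used that $\sigma_d\mathcal M_d$ is the set of matrices defining the Hecke operator $T(d^2)$. This eigenvalue is real, and
$$\sum_{d>0,\ (d,N)=1}\frac{\psi\overline\chi_g(d)\,\sa_g(d^2)}{d^\nu}=\frac{L^N(M,0)}{L^N(\psi^2,2\nu)}\ .$$

To integrate $K$, put $\zeta=-\overline\tau_2$, so that $\overline{g(\tau_2)}=g^*(\zeta)$. In the disc coordinate $u=(\zeta-\tau_1)/(\zeta-\overline\tau_1)$ we have $\kappa=1-|u|^2$. The mean value property of the holomorphic function $(\zeta-\overline\tau_1)^{k_g}g^*(\zeta)$ gives
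$$\int_\HH K\,\overline{g(\tau_2)}\,y_2^{k_g-2}\,d\mathrm{Re}(\tau_2)\,dy_2=(2i)^{-k_g}\,\frac{4\pi}{k_g+j}\,g^*(\tau_1)\ .$$
The product with $g^*$ in the variable $\tau_1$ contributes $\langle g,g\rangle$. By lemma \ref{lemtopS}, the constant in front of the ratio of $L$-values in $R\,Q_g$ is a non-zero rational multiple of $(2\pi i)^{j+1}i^{k_g}\pi^{k_g}$, and $j+1+k_g=\nu+1$.
\end{proof}

\subsection{Proof of theorem \ref{thmsym}}
By duality, $B=\Hom(M(g),M(g))(-m-1)$. By proposition \ref{propA}, the trace zero part of $\Hom(A,B)$ is therefore $M$. Push the extension of proposition \ref{propreg} out to $M$. This does not change $\phi(x(\Omega))$, because $\phi$ vanishes on the scalars. Since $\nu\geq k_g$, we have $F^0M=0$.

Let $\varepsilon$ be a de Rham generator of $[\psi](\nu)$. Then $(2\pi i)^\nu G(\psi)\varepsilon$ is a Betti generator, and $F_\infty\varepsilon=-\varepsilon$ by the parity assumption. Let $J\in\Ad M(g)_B$ be the real Frobenius of $M(g)$. It spans $\Ad M(g)^+_B$. Hence $\varrho(M)=1$, and
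$$x=x_0\,J\otimes\varepsilon\ ,\qquad M_B^+=\Ad M(g)_B^-\otimes(2\pi i)^\nu G(\psi)\varepsilon$$
for some $x_0\in\C$. Since $\det\Ad M(g)=E(0)$, formula \eqref{cplus} gives
$$c^+(\cE)\sim x_0\,(2\pi i)^{2\nu}G(\psi)^2\ .$$
The map $J$ exchanges $w_g$ and $w_g'$, so $\phi(J)=\pm1/Q_g$ by lemma \ref{lemperiods}. As $G(\psi)\Omega$ is a de Rham generator of $A$, we find that $x_0\sim G(\psi)\,R\,Q_g$. Thus
$$c^+(\cE)\ \sim\ R\,Q_g\,(2\pi i)^{2\nu}\,G(\psi)^3\ .$$
Both Dirichlet $L$-values in proposition \ref{propRS} are critical, and their product is $\sim(2\pi i)^{3\nu+1}G(\psi)^3$. We conclude that $c^+(\cE)\sim L(M,0)$. \qed

\begin{rem}
The hypothesis $m\geq1$ was used to control the poles of the Eisenstein series, to separate $\cN$ from the rest of the cohomology, and to dispose of $B_0$. It excludes the near-central point $n=k_f=k_g+k_h-1$ for triple products, and the case $k_g=\nu=2$ with $\psi$ odd for symmetric squares. The construction yields one class, and says nothing about regulator determinants when $\varrho(M)\geq2$.
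\end{rem}

\begin{thebibliography}{99}
\bibitem{An} G. Ancona, \emph{D\'ecomposition de motifs ab\'eliens}, Manuscripta Math. 146 (2015).
\bibitem{BaC} J. Bajpai, M. Cavicchi, \emph{Bloch--Beilinson conjectures for Hecke characters and Eisenstein cohomology of Picard surfaces}, arXiv:2203.16435.
\bibitem{Be1} A. Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).
\bibitem{Be2} A. Beilinson, \emph{Higher regulators of modular curves}, Contemp. Math. 55 (1986).
\bibitem{Br} F. Brown, \emph{A class of non-holomorphic modular forms I}, Res. Math. Sci. 5 (2018).
\bibitem{BC} F. Brunault, M. Chida, \emph{Regulators for Rankin--Selberg products of modular forms}, arXiv:1503.04626.
\bibitem{Ca} A. Caspar, \emph{Realisations of Kummer--Chern--Eisenstein motives}, arXiv:math/0405324.
\bibitem{De} P. Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, part 2 (1979).
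\bibitem{Den} C. Deninger, \emph{Higher regulators and Hecke $L$-series of imaginary quadratic fields II}, Ann. of Math. 132 (1990).
\bibitem{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{GPR} S. Gelbart, I. Piatetski-Shapiro, S. Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. 1254, 1987.
\bibitem{Ha} G. Harder, \emph{Eisensteinkohomologie und die Konstruktion gemischter Motive}, Lecture Notes in Math. 1562, 1993.
\bibitem{Harr} M. Harris, \emph{Automorphic forms of $\overline\partial$-cohomology type as coherent cohomology classes}, J. Differential Geom. 32 (1990).
\bibitem{Ho} R. Howe, \emph{Perspectives on invariant theory}, The Schur lectures (1992), Israel Math. Conf. Proc. 8, 1995.
\bibitem{HKM} T.-H. Huang, A. Kazi, L. Marannino, \emph{New perspectives on $p$-adic regulator formulae}, arXiv:2601.05406.
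\bibitem{HM} A. Huber, S. M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.
\bibitem{KLZ} G. Kings, D. Loeffler, S. L. Zerbes, \emph{Rankin--Eisenstein classes for modular forms}, Amer. J. Math. 142 (2020).
\bibitem{KZ} M. Kontsevich, D. Zagier, \emph{Periods}, in Mathematics unlimited: 2001 and beyond, Springer, 2001.
\bibitem{Le} F. Lemma, \emph{On higher regulators of Siegel threefolds II: the connection to the special value}, arXiv:1409.8391.
\bibitem{LZ} D. Loeffler, S. L. Zerbes, \emph{Iwasawa theory for the symmetric square of a modular form}, arXiv:1512.03678.
\bibitem{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem{ST} P. Sally, M. Tadi\'c, \emph{Induced representations and classifications for $GSp(2,F)$ and $Sp(2,F)$}, M\'em. Soc. Math. France 52 (1993).
\bibitem{SS} M. Sangiovanni Vincentelli, C. Skinner, \emph{An Euler system for the adjoint of a modular form}, preprint.
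\bibitem{Sch} C.-G. Schmidt, \emph{$p$-adic measures attached to automorphic representations of $GL(3)$}, Invent. Math. 92 (1988).
\bibitem{Sc1} A. J. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).
\bibitem{Sc2} A. J. Scholl, \emph{Remarks on special values of $L$-functions}, in $L$-functions and arithmetic, London Math. Soc. Lecture Note Ser. 153, 1991.
\bibitem{St} J. Sturm, \emph{Special values of zeta functions, and Eisenstein series of half integral weight}, Amer. J. Math. 102 (1980).
\bibitem{Su} J. Su, \emph{Coherent cohomology of Shimura varieties and automorphic forms}, arXiv:1810.12056.
\end{thebibliography}

\end{document}
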